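\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Ov}{\mathscr{O}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\CGE}{\mathrm{CGE}}
\newcommand{\Sph}{\mathrm{Sph}}
\newcommand{\TUE}{\mathrm{TUE}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spn}{span}

\title{\scshape\large On the singular values of the eigenvector matrix\\ of non-Hermitian random matrices}
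\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the limiting singular value distribution, on the logarithmic scale, of the matrix of unit eigenvectors of a non-Hermitian random matrix of size $N$. For every $\al\in(0,1)$, its singular value of index $\al N$ is $N^{-\al/2+o(1)}$. This law is universal: it holds for the spherical and truncated unitary ensembles, and for real and complex matrices with i.i.d.\ subgaussian entries, including random signs. It implies that all $N$ eigenvectors lie within distance $N^{-\al/2+o(1)}$ of a single subspace of dimension $\al N$. For i.i.d.\ matrices, the proof factorizes the eigenvector matrix over spectral scales, compares each factor with its Gaussian counterpart, and controls the product through the nonpositive curvature of the cone of positive matrices.
\end{abstract}

\tableofcontents

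\section{Introduction}

\subsection{Integrable ensembles and i.i.d.\ matrices}\label{sec:ens}

Two classes of $N\times N$ random matrices $X$ are treated below.
\begin{enumerate}
\item \emph{Integrable ensembles.} The complex Ginibre ensemble $\CGE(N)$ has i.i.d.\ complex Gaussian entries of variance $1/N$. The spherical ensemble $\Sph(N)$ is the law of $X_1X_2^{-1}$ for two independent such matrices. The truncated unitary ensemble $\TUE(N,M)$ is the law of the top-left $N\times N$ corner of a Haar unitary matrix of size $N+M$. We allow any sequence $M=M(N)\ge N$.
\item \emph{I.i.d.\ matrices.} The entries of $\sqrt N X$ are independent copies of a fixed centered subgaussian variable $x$ with $\E|x|^2=1$. Either $x$ is real (\emph{real case}), or its real and imaginary parts are i.i.d.\ (\emph{complex case}). The law of $x$ may be discrete, and no further moments are prescribed.
\end{enumerate}
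Let $\la_1,\dots,\la_N$ be the eigenvalues of $X$, repeated according to algebraic multiplicity, and let $r_i$ be a right eigenvector of norm one for $\la_i$. The \emph{eigenvector matrix} is
$$
R=(r_1|\cdots|r_N),
$$
and its singular values are $\sigma_1(R)\ge\dots\ge\sigma_N(R)$. They depend only on $X$ when the spectrum is simple; otherwise any measurable choice of the $r_i$ is allowed. For real $t>0$ we write $\sigma_t=\sigma_{\lceil t\rceil}$.

\subsection{Results}

How far from orthogonal is the eigenbasis of a random matrix? Since the work of Chalker and Mehlig \cite{CM}, this question has been approached through the overlaps
$$
\Ov_{ij}=\big((R^*R)^{-1}\big)_{ij}\,(R^*R)_{ji}.
$$
In $\CGE(N)$, a bulk diagonal overlap is of order $N$ and has an inverse gamma limit, by Bourgade and Dubach \cite{BD} and Fyodorov \cite{Fy}. Dubach \cite{Du} obtained the same limit for $\Sph(N)$, and for $\TUE(N,M)$ at the origin. Universality for i.i.d.\ matrices is due to Osman \cite{Os}; see \cite{RealOv} for the non-real eigenvalues of real matrices. Angles and off-diagonal overlaps are studied in \cite{BGZ,BD,CEX}, and higher correlations in \cite{CR}.

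Each of these results involves a bounded number of eigenvalues. The geometry of the basis as a whole is described by the singular values of $R$, on which overlaps give information through
$$
\sum_k\sigma_k(R)^2=N,\qquad \sum_k\sigma_k(R)^{-2}=\sum_i\Ov_{ii}.
$$
These identities yield bounds on the condition number of $R$, as in \cite{BKMS}. When the second sum is $N^{2+o(1)}$, they place most singular values between $N^{-1/2-o(1)}$ and $N^{o(1)}$. To our knowledge, the distribution inside this range was not known, even for $\CGE(N)$.

\begin{enumerate}
\item \textbf{A limit law for the eigenvector matrix.} Our main result is that the singular values decay geometrically across the whole range.

\begin{theorem}\label{thm:main}
Let $X$ belong to any of the ensembles of Section \ref{sec:ens}. For every $\al\in(0,1)$,
$$
\frac{\log\sigma_{\al N}(R)}{\log N}\xrightarrow[N\to\infty]{}-\frac{\al}{2}\qquad\text{in probability.}
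$$
Equivalently, the empirical distribution of the numbers $-\log\sigma_k(R)^2/\log N$ converges weakly, in probability, to the uniform distribution on $[0,1]$.
\end{theorem}

The limit is the same for all entry distributions, for both symmetry classes, and for the three different eigenvalue densities of the integrable ensembles. The theorem makes no assertion about the $o(N)$ largest or smallest singular values.

\item \textbf{Widths and volumes.} Two typical unit eigenvectors of $\CGE(N)$ have a scalar product of order $N^{-1/2}$, like two independent uniform vectors \cite{BGZ,BD}. A matrix with $N$ independent uniform columns has bulk singular values of order one. The eigenbasis is much closer to being linearly dependent. We write $\vol$ for the volume of the parallelepiped spanned by a family of vectors.

\begin{corollary}\label{cor:width}
In all these ensembles, for $\al\in(0,1)$ and $k=\lfloor\al N\rfloor$,
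$$
\min_{\dim F=k}\ \max_{1\le i\le N}\dist(r_i,F)=N^{-\al/2+o(1)},\qquad
\max_{|I|=k}\ \vol(r_i:i\in I)=N^{-(\al^2/4+o(1))N},
$$
where $F$ ranges over linear subspaces of $\C^N$ and $o(1)$ tends to zero in probability.
\end{corollary}

\begin{proof}
The square of the first quantity lies between $N^{-1}\sum_{j>k}\sigma_j^2$ and $\sigma_{k+1}^2$. By the Cauchy--Binet formula, the square of the second lies between $2^{-N}\prod_{j\le k}\sigma_j^2$ and $\prod_{j\le k}\sigma_j^2$. Apply Theorem \ref{thm:main} and $\sigma_1\le\sqrt N$.
\end{proof}

In the integrable ensembles we also find $|\det R|=N^{-N/4+o(N)}$, and show that no rescaling of the eigenvectors reduces the spread of the singular values at leading order (Theorem \ref{thm:integrable}).

\item \textbf{Mesoscopic invariant subspaces.} For i.i.d.\ matrices, the same law appears at every mesoscopic scale. Take a square of side $\delta$ in the bulk and cut it into $K^2$ equal squares, where $K$ is a small power of $N$. Choose an orthonormal basis in the invariant subspace of each small square. The union of these bases has singular value $K^{-\al}N^{o(1)}$ at relative index $\al$. Moreover, almost all nonzero singular values of the spectral projector of the large square are $\delta^{-1}N^{o(1)}$. This is Proposition \ref{prop:window}.
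\end{enumerate}

\subsection{Synoptic table of exponents}

All sizes are given up to a factor $N^{o(1)}$.
\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|c|c|c|}
\hline
Quantity & Size & Ensembles & Statement\\
\hline
$\sigma_{\al N}(R)$ & $N^{-\al/2}$ & all & Theorem \ref{thm:main}\\
Distance of $r_1$ to the span of $\al N$ random others & $N^{-\al/2}$ & integrable & Lemma \ref{lem:partial}\\
$|\det R|^{1/N}$ & $N^{-1/4}$ & integrable & Theorem \ref{thm:integrable}\\
Spectral projector at scale $\delta$ & $\delta^{-1}$ & i.i.d. & Proposition \ref{prop:window}\\
Change of basis from scale $\delta/K$ to $\delta$ & $K^{-\al}$ & i.i.d. & Proposition \ref{prop:window}\\
\hline
\end{tabular}
\end{center}

\subsection{Method, notations and conventions}

\paragraph{Schur form and scales.}
The integrable case starts from the product decompositions of \cite{BD,Du}. We read the partial products as distances between an eigenvector and the span of some of the others. These distances bound the singular values of $R$ from above, and they also determine $|\det R|$, which forces the upper bounds to be sharp.

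No such formula is available for general entries. There we write $R$ as a product of finitely many matrices, each of which connects two nearby spectral scales. In the Gaussian case a single factor is analyzed by a matrix version of the recursion of Chalker and Mehlig. It is then expressed through a small number of regularized resolvents, which makes a Lindeberg comparison possible. Finally, we recover the singular values of the whole product from those of single factors and of consecutive pairs.

Several ideas here have precedents. Rational approximation of spectral projectors is classical, and is related to the construction of invariant subspaces by Haagerup and Schultz \cite{HS}. Our treatment of third moments is a version of the unmatched index argument in Green function comparison; see for instance \cite{SX}. The last step is in the spirit of the avalanche principle of Goldstein and Schlag \cite{GS}, whose link with negative curvature is developed in \cite{OR}.

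\paragraph{Notations.}
We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms, and $\D$ for the unit disk. We repeatedly use
\begin{equation}\label{eq:weyl}
\sigma_{j+k-1}(A+B)\le\sigma_j(A)+\sigma_k(B),\qquad
\sigma_{j+k-1}(AB)\le\sigma_j(A)\sigma_k(B),\qquad
\sigma_k(A)\le\frac{\|A\|_2}{\sqrt k}.
\end{equation}
A random $o(1)$ tends to zero in probability. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$.

A random $n\times n$ matrix $A$, where $n\to\infty$ may be random, \emph{has slope $\ell>0$} if
$$
\sigma_{\al n}(A)=N^{-\al\ell+o(1)}\qquad\text{for every }\al\in(0,1).
$$
This property is unaffected by perturbations of rank $o(n)$. Theorem \ref{thm:main} says that $R$ has slope $1/2$.

\section{Spherical and truncated unitary ensembles}

The three integrable ensembles are treated together. Throughout this section the eigenvalues are listed in a uniformly random order.

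\subsection{Schur form and eigenvalues}

Put $\chi=0,1,-1$ for $\CGE(N)$, $\Sph(N)$ and $\TUE(N,M)$ respectively, and $M=N$ in the first two cases. On $\C$, or on $\D$ when $\chi=-1$, define
$$
s(z,w)=\frac{M|z-w|^2}{(1+\chi|z|^2)(1+\chi|w|^2)},\qquad
\mu(\dd w)=\frac{M\,\dd^2w}{\pi(1+\chi|w|^2)^2}.
$$
Both are invariant under the isometries of the plane, the sphere or the hyperbolic disk. Moving $z$ to the origin gives, in all three geometries,
\begin{equation}\label{eq:area}
\mu\{w:s(z,w)\le t\}=t\qquad(0\le t\le N).
\end{equation}
This identity is the reason why the three ensembles have the same exponent.

The eigenvalues form a determinantal process with a projection kernel of rank $N$; see \cite{HKPV}. Its intensity is $p(w)\mu(\dd w)$, where $p=1$ for $\Sph(N)$, and
$$
p(w)=e^{-N|w|^2}\sum_{j<N}\frac{(N|w|^2)^j}{j!},\qquad
p(w)=(1-|w|^2)^{M+1}\sum_{j<N}\binom{M+j}{j}|w|^{2j}
$$
for $\CGE(N)$ and $\TUE(N,M)$. These are Poisson and negative binomial probabilities, so $p\le1$. When $s(0,w)\le N$, the underlying variable has mean $s(0,w)+O(1)$ and variance $O(N)$. By Chebyshev's inequality, for every $\beta>0$,
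\begin{equation}\label{eq:bulk}
p(w)\to1\quad\text{uniformly on }\{s(0,w)\le(1-\beta)N\}.
\end{equation}
Conditionally on $\la_1$, the other eigenvalues are again determinantal. Their intensity is obtained from $p\mu$ by removing a positive measure of mass one, and their two-point function is at most the product of their one-point functions.

Define the \emph{partial overlaps}
$$
\Ov^{(k)}=\dist\big(r_1,\spn(r_2,\dots,r_k)\big)^{-2},\qquad 1\le k\le N.
$$
Thus $\Ov^{(k)}$ is the squared norm of the linear form on $\spn(r_1,\dots,r_k)$ that equals $1$ at $r_1$ and vanishes at $r_2,\dots,r_k$. It is therefore the diagonal overlap of $\la_1$ in the top-left $k\times k$ block of the Schur form. The inductions that prove \cite[Theorem 2.2]{BD} and \cite[Theorems 2.6 and 3.5]{Du} establish the following for every $k$.

\begin{proposition}[Bourgade--Dubach, Dubach]\label{prop:product}
Conditionally on $(\la_1,\dots,\la_N)$,
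$$
\Ov^{(k)}\stackrel{d}{=}\prod_{j=2}^k\Big(1+\frac{\xi_j}{s(\la_1,\la_j)}\Big),
$$
where the $\xi_j\ge0$ are i.i.d., with a law that does not depend on the eigenvalues, $\E\xi_j=1$ and $\E\xi_j^2\le4$.
\end{proposition}

\subsection{Distribution of the singular values}

\begin{lemma}\label{lem:partial}
For all $k$, $\E\log\Ov^{(k)}\le\frac kN(\log N+3)$. If $k/N\to\al\in[0,1]$, then $\log\Ov^{(k)}/\log N\to\al$ in $L^1$.
\end{lemma}

\begin{proof}
Write $s_j=s(\la_1,\la_j)$. Jensen's inequality, exchangeability and \eqref{eq:area} give
$$
\E\log\Ov^{(k)}\le\frac{k-1}{N-1}\,\E\sum_{j=2}^N\log\Big(1+\frac1{s_j}\Big)
\le\frac kN\Big(\int_0^N\log\Big(1+\frac1t\Big)\dd t+1\Big),
$$
where the final $1$ accounts for the terms with $s_j>N$. This proves the first claim.

Fix a small $\beta>0$ and condition on $\la_1=z$ with $s(0,z)\le(1-\beta)N$. By \eqref{eq:area} and \eqref{eq:bulk}, this region has probability $1-\beta+o(1)$. For large $N$, the triangle inequality in the relevant geometry shows that $s(z,w)\le N^{1-\beta}$ implies $s(0,w)\le(1-\beta/2)N$. Set
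$$
Y_j=\log(1+\xi_j/s_j)\,\mathbf 1\{N^\beta\le s_j\le N^{1-\beta}\}.
$$
By \eqref{eq:area} and \eqref{eq:bulk} again, uniformly in $z$,
$$
\E\sum_{j=2}^kY_j=\big(\al(1-2\beta)+o(1)\big)\log N,\qquad
\E\sum_{j=2}^kY_j^2\le4\int_{N^\beta}^\infty\frac{\dd t}{t^2}=o(1).
$$
The bound on the two-point function reads $(N-2)\E Y_2Y_3\le(N-1)(\E Y_2)^2$. As $k\le N$, it implies $(k-1)(k-2)\E Y_2Y_3\le((k-1)\E Y_2)^2$, so the variance of $\sum_{j=2}^kY_j$ is $o(1)$. Since $\beta$ is arbitrary, $\log\Ov^{(k)}\ge(\al-o(1))\log N$ in probability. Together with $\log\Ov^{(k)}\ge0$ and the bound on the mean, this gives convergence in $L^1$.
\end{proof}

\begin{theorem}\label{thm:integrable}
In the three integrable ensembles, $R$ has slope $1/2$ and $|\det R|=N^{-N/4+o(N)}$. Moreover, for $\al\in(0,1)$,
\begin{equation}\label{eq:optimal}
\inf_V\ \sum_{j\le\al N}\log\sigma_j(V)=\Big(\frac{\al(1-\al)}4+o(1)\Big)N\log N,
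\end{equation}
where $V$ ranges over all matrices with $V^{-1}XV$ diagonal and $|\det V|=1$. The matrix $V=|\det R|^{-1/N}R$ attains this asymptotic value.
\end{theorem}

\begin{proof}
Let $F_k=\spn(r_1,\dots,r_k)$. By exchangeability, $\dist(r_i,F_k)^{-2}$ has the law of $\Ov^{(k+1)}$ for every $i>k$. Since $\vol(r_1,\dots,r_k)=\prod_{j\le k}\dist(r_j,F_{j-1})$, Lemma \ref{lem:partial} and dominated convergence give
\begin{equation}\label{eq:vol}
\frac{\log\vol(r_1,\dots,r_k)}{N\log N}\to-\frac{\al^2}4\quad\text{in }L^1\text{ when }\frac kN\to\al\in[0,1].
\end{equation}
The case $k=N$ is the statement about the determinant.

Take $k=\lfloor\al N\rfloor$ and $\beta>0$. By Lemma \ref{lem:partial}, all but $o(N)$ columns of $R$ lie within $N^{-\al/2+\beta}$ of $F_k$. Hence $R$ is the sum of a matrix of rank at most $k+o(N)$ and a matrix of Hilbert--Schmidt norm at most $N^{1/2-\al/2+\beta}$. By \eqref{eq:weyl}, with probability tending to one,
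$$
\sigma_{(\al+2\beta)N}(R)\le\beta^{-1/2}N^{-\al/2+\beta}.
$$
Put $x_j=-\log\sigma_j(R)^2/\log N$. This sequence is nondecreasing and bounded below by $-1$, and we have just shown that $x_{\lceil\al N\rceil}\ge\al-o(1)$ for every $\al\in(0,1)$. Therefore $\E\frac1N\sum_j(x_j-j/N)_-\to0$. On the other hand, \eqref{eq:vol} with $k=N$ gives $\E\frac1N\sum_j(x_j-j/N)\to0$. It follows that $\E\frac1N\sum_j|x_j-j/N|\to0$, and by monotonicity $R$ has slope $1/2$.

Up to the order of its columns, any admissible $V$ is $R\Delta$ with $\Delta$ diagonal and $|\det\Delta|=|\det R|^{-1}$. The product of the $k$ largest singular values of $V$ bounds the volume of any $k$ of its columns. Averaging logarithms over all $k$-subsets,
$$
\sum_{j\le k}\log\sigma_j(V)\ge\E\big[\log\vol(r_1,\dots,r_k)\,\big|\,X\big]-\frac kN\log|\det R|.
$$
By \eqref{eq:vol}, this is the lower bound in \eqref{eq:optimal}. The convergence of the $x_j$ shows that $|\det R|^{-1/N}R$ attains it.
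\end{proof}

\section{Matrices with independent entries}

From now on $X$ is an i.i.d.\ matrix. The Ginibre matrix associated with $X$ is the Gaussian matrix of the same symmetry class. Three resolvent estimates needed along the way are proved in Section \ref{sec:estimates}, using only the following known facts. In these statements $\eps,\theta>0$ are fixed and arbitrary.

\begin{itemize}
\item[(A)] \emph{Local circular law} \cite{BYY}. W.o.p., every square $Q\subset\{|z|\le1-\eps\}$ of side at least $N^{-1/2+\theta}$ contains $(1+o(1))N|Q|/\pi$ eigenvalues, with a deterministic $o(1)$ bound that is uniform in $Q$.

\item[(B)] \emph{Bounded Green function} \cite[Theorem 5.2]{AEK}. Let
$$
\mathbf H(Y)=\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix},\qquad \mathbf G(z,\eta)=\big(\mathbf H(z-X)-i\eta\big)^{-1}.
$$
Uniformly in $|z|\le1-\eps$ and $\eta\ge N^{-1+\theta}$, w.o.p.\ $\max_{a,b}|\mathbf G_{ab}(z,\eta)|\le C$. This holds uniformly over matrices with independent centered entries of variance $1/N$ and given bounds on the moments of $\sqrt NX_{ab}$. Taking the trace, w.o.p.\ $z-X$ has at most $CNt$ singular values below $t$, for all $t\ge N^{-1+\theta}$.

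\item[(C)] \emph{Extreme singular values.} W.o.p.\ $\|X\|\le C$. For each $D$ there is $B$ such that $\Pb(\|(z-X)^{-1}\|>N^B)=O(N^{-D})$, uniformly in $z\in\D$ \cite{TV}. For each fixed $z$, $\Pb(\|(z-X)^{-1}\|>N^{1+\theta})\to0$ \cite{PZ}.

\item[(D)] \emph{Bulk universality} \cite{MO,DY,Os2}. For each fixed non-real $z\in\D$, the one- and two-point correlation measures of the points $\sqrt N(\la_i-z)$ converge, against smooth compactly supported functions, to the densities $1/\pi$ and $\pi^{-2}(1-e^{-|w_1-w_2|^2})$.
\end{itemize}
Fact (D) serves only to show that most eigenvalues have no very close neighbor.

\subsection{Cells and invariant subspaces}

For a set $S\subset\C$, let $P_S$ be the spectral (Riesz) projector of $X$ for the eigenvalues in $S$. Let $E_S$ be its range and $n_S=\dim E_S$. Let $U_S$ be an $N\times n_S$ matrix whose columns form an orthonormal basis of $E_S$, and let $\Pi_S=U_SU_S^*$.

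Fix $\eps>0$ and put $\mathcal B=\{|z|\le1-\eps,\ |\operatorname{Im}z|\ge\eps\}$. In the complex case, a \emph{cell} of side $\delta$ is a half-open square $Q\subset\mathcal B$ of side $\delta$. In the real case it is a union $Q\cup\overline Q$ of such a square in the upper half-plane and its complex conjugate. In both cases its \emph{center} is the center of $Q$. We always take
$$
\delta=N^{-d+o(1)},\qquad 0<d<1/2,
$$
with $d$ fixed. By (A), w.o.p.\ every such cell $c$ has $n_c=(\nu+o(1))N\delta^2$, where $\nu=1/\pi$ in the complex case and $\nu=2/\pi$ in the real case.

Statements about a cell refer to an arbitrary deterministic sequence of cells, so they hold uniformly in its position. In particular, if a property of a cell holds with probability tending to one, then by Markov's inequality it holds for all but a proportion $o(1)$ of any deterministic family of cells of that side.

For an integer $K$, cut $c$ into $K^2$ cells $c'$ of side $\delta/K$. Then $E_c=\bigoplus E_{c'}$, a sum which is not orthogonal. Write $(U_{c'})_{c'\subset c}$ for the matrices $U_{c'}$ placed side by side, and define the $n_c\times n_c$ \emph{gluing matrix}
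$$
G_{c,K}=U_c^*\,(U_{c'})_{c'\subset c}.
$$

\begin{proposition}\label{prop:window}
There is an absolute constant $C_0$ such that, for every cell $c$ of side $\delta=N^{-d+o(1)}$:
\begin{enumerate}
\item[(i)] $\sigma_{\al n_c}(P_c)=\delta^{-1}N^{o(1)}$ for every $\al\in(0,1)$;
\item[(ii)] if $K=N^{\ell+o(1)}$ with $0<\ell<(1-2d)/C_0$, then $G_{c,K}$ has slope $\ell$.
\end{enumerate}
\end{proposition}

The upper bound in (i) follows from Lemma \ref{lem:rational} below, which shows that for every $\beta>0$, w.o.p.,
\begin{equation}\label{eq:Pupper}
P_c=\big(\text{a matrix of rank }o(N\delta^2)\big)+\big(\text{a matrix of norm at most }N^\beta/\delta\big).
\end{equation}

\subsection{Schur form and the Gaussian case}

\begin{lemma}\label{lem:angles}
Let $X$ be a real or complex Ginibre matrix and $c$ a cell with side $\delta$ and center $z$. Let $S_0$ be a deterministic Borel subset of the annulus $\{\delta\log N\le|w-z|\le1/\log N\}$. Put $S=S_0$ in the complex case, $S=S_0\cup\overline{S_0}$ in the real case, and
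$$
h=\frac1N\sum_{\la_i\in S_0}\frac1{|\la_i-z|^2}.
$$
Then $\sigma_{\al n_c}\big((1-\Pi_S)U_c\big)=e^{-h/2}N^{o(1)}$ for every $\al\in(0,1)$.
\end{lemma}

\begin{proof}
Condition on the spectrum. By (A) we may assume that $n=n_c$ is of order $N\delta^2$ and that $h\le C\log N$. Take a Schur form in which the eigenvalues in $S$ come first and those in $c$ come next.

In the complex case, the diagonal blocks are the eigenvalues, and the entries above them are i.i.d.\ complex Gaussians of variance $1/N$. In the real case we use the real Schur form and its Jacobian \cite[Section 5]{Ed}. A pair $x\pm iy$ has a block
$$
D=\begin{pmatrix}x&b\\-b'&x\end{pmatrix},\qquad bb'=y^2,\quad b\ge b'>0,
$$
where $t=b-b'$ has conditional density proportional to $t(t^2+4y^2)^{-1/2}e^{-Nt^2/2}$. Given the blocks, the entries above them are i.i.d.\ real Gaussians of variance $1/N$. With probability tending to one, $t\le N^{-1/2}\log N$ for all blocks. Each block belonging to $S$ or $c$ is then within $o(\delta)$ of $\left(\begin{smallmatrix}x&y\\-y&x\end{smallmatrix}\right)$, and is diagonalized by a matrix of condition number $\sqrt{b/b'}=1+o(1)$.

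Let $T_c$ be the $n\times n$ diagonal part of the Schur form that belongs to $c$. Its Gaussian part has norm $O(\sqrt{n/N})$ with probability tending to one. We may therefore assume that
\begin{equation}\label{eq:normal}
\|T_c-T^0\|\le C\delta,
\end{equation}
where $T^0=zI$ in the complex case, and $T^0$ is normal with spectrum $\{z,\bar z\}$ in the real case. We now condition also on $T_c$ and on all diagonal blocks.

In Schur coordinates on $E_S\oplus E_c$, the space $E_S$ is spanned by the first $n_S$ basis vectors, and $E_c$ is the range of a matrix $V=\binom ZI$ such that $XV=VT_c$. Put $\Gamma=V^*V$. We can take $U_c=V\Gamma^{-1/2}$, so $(1-\Pi_S)U_c$ has the singular values of $\Gamma^{-1/2}$.

The rows of $Z$ are determined from the bottom up, one diagonal block at a time. Consider the block $D$ of an eigenvalue $\la\in S_0$, and put $\rho=|\la-z|$. Let $w$ be the corresponding row (or two rows) of $Z$, let $V_0$ be the part of $V$ below $w$, and let $g$ be the Gaussian entries to the right of $D$. Then $Dw+gV_0=wT_c$. With $\Gamma_0=V_0^*V_0$, the step takes the form
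\begin{equation}\label{eq:step}
wT_c-Dw=\gamma\,\Gamma_0^{1/2},\qquad \Gamma_1=\Gamma_0+w^*w,
\end{equation}
where $\gamma$ has i.i.d.\ Gaussian entries of variance $1/N$ and is independent of $V_0$. The recursion starts at $I$ and ends at $\Gamma$. The $o(1)$ terms below are uniform in $\la$.

\emph{Upper bound on the mean.} Diagonalizing $D$ in \eqref{eq:step} gives
$$
\E[w^*w\mid V_0]\le\frac{1+o(1)}N\sum_{\zeta}(T_c-\zeta)^{-*}\,\Gamma_0\,(T_c-\zeta)^{-1},
$$
where $\zeta$ runs over the eigenvalues of $D$. By \eqref{eq:normal}, $(T_c-\zeta)^{-1}=(T^0-\zeta)^{-1}+O(\delta/\rho^2)$. Moreover $\sum_\zeta(T^0-\zeta)^{-*}(T^0-\zeta)^{-1}$ equals $\rho^{-2}I$ in the complex case and $(\rho^{-2}+|\bar\la-z|^{-2})I$ in the real case. Since $\delta\ll\rho\ll1$,
$$
\|\E\Gamma_1\|\le\Big(1+\frac{1+o(1)}{N\rho^2}\Big)\|\E\Gamma_0\|.
$$
Hence $\|\E\Gamma\|\le e^{h'}$ for some $h'=(1+o(1))h$.

\emph{Lower bound on the determinant.} Let $\tilde w=w\Gamma_0^{-1/2}$. Then
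$$
\det\Gamma_1/\det\Gamma_0=\det(1+\tilde w\tilde w^*)\ge1+\|\tilde w\|_2^2.
$$
By \eqref{eq:step}, $\tilde w=\mathcal L^{-1}\gamma$, where $\mathcal L(v)=v\,\Gamma_0^{1/2}T_c\Gamma_0^{-1/2}-Dv$. The eigenvalues of $\mathcal L$ are the differences between those of $T_c$ and those of $D$, and do not depend on $\Gamma_0$. If $(\omega_k)$ are their inverses, then in both symmetry classes
$$
a:=\frac1N\sum_k|\omega_k|^2=(1+o(1))\frac{n}{N\rho^2}=o(1).
$$
Given $V_0$, the variable $\|\tilde w\|_2^2$ is distributed as $N^{-1}\sum_k\sigma_k(\mathcal L^{-1})^2|g_k|^2$, with independent standard real or complex Gaussians $g_k$. By Weyl's inequalities, $(\log\sigma_k(\mathcal L^{-1}))_k$ majorizes $(\log|\omega_k|)_k$. The function $(x_k)\mapsto\E\log(1+N^{-1}\sum_ke^{2x_k}|g_k|^2)$ is convex and symmetric, hence monotone for majorization. Therefore
$$
\E\big[\log(1+\|\tilde w\|_2^2)\mid V_0\big]\ge\E\log\Big(1+\frac1N\sum_k|\omega_kg_k|^2\Big)\ge a-\frac32a^2.
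$$
Summing over the steps gives $\E\frac1n\log\det\Gamma\ge(1-o(1))h$.

The first bound implies $\E\frac1n\Tr(\log\Gamma-h')_+\le1$. The second implies $\E\frac1n\Tr(\log\Gamma-h')\ge-o(\log N)$. Together they give $\E\frac1n\Tr|\log\Gamma-h|=o(\log N)$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:window} for Ginibre matrices]
(i) Let $S_0$ be the whole annulus. Tiling it by squares of side $\delta$ and using (A), we get $h=2\log(1/\delta)+o(\log N)$. As $P_c$ vanishes on $E_S$, we have $P_c(1-\Pi_S)U_c=U_c$. By \eqref{eq:weyl},
$$
\sigma_j(P_c)\,\sigma_{n_c+1-j}\big((1-\Pi_S)U_c\big)\ge1,
$$
and Lemma \ref{lem:angles} gives the lower bound. The upper bound is \eqref{eq:Pupper}.

(ii) Write $G=G_{c,K}$ and $n=n_c$. We first bound the singular values of $G$ from above. Fix a rational $\al=p/q\in(0,1)$ and a small $\beta>0$. Number the $K$ vertical strips of small squares in $Q$ consecutively. Let $S$ be the union of the subcells whose strip number is congruent to one of $1,\dots,p$ modulo $q$. By (A), $n_S=(\al+o(1))n$.

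All but a proportion $o(1)$ of the subcells $c'$ have their center $z'$ at distance more than $\delta/\log N$ from $\partial Q$. For such a $c'$, apply Lemma \ref{lem:angles} with
$$
S_0=S\cap\{(\delta/K)\log N\le|w-z'|\le\delta/\log N\}.
$$
By (A), $h=2\al\log K+o(\log N)$. Enlarging the set to $S$ can only decrease the singular values in the lemma. So, with probability tending to one, $(1-\Pi_S)U_{c'}$ has at most $\beta n_{c'}$ singular values above $K^{-\al}N^\beta$.

It follows that, with probability tending to one, $(U_{c'})_{c'\subset c}$ is the sum of a matrix of rank at most $(\al+2\beta)n$ and a matrix of Hilbert--Schmidt norm at most $\sqrt nK^{-\al}N^\beta$. By \eqref{eq:weyl}, $\sigma_{(\al+4\beta)n}(G)\le\beta^{-1/2}K^{-\al}N^\beta$. Varying $\al$ and $\beta$, we obtain
\begin{equation}\label{eq:Gupper}
\sigma_{\al n}(G)\le K^{-\al}N^{o(1)}\qquad\text{for all }\al\in(0,1).
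\end{equation}

The lower bound comes from the duality between left and right eigenvectors. Let $W_c$ be an orthonormal basis of the range of $P_c^*$, and put $\widetilde G=W_c^*(W_{c'})_{c'\subset c}$. This is the complex conjugate of a gluing matrix of $X^{\mathrm t}$, so it also satisfies \eqref{eq:Gupper}. Write $P_c=U_c\Sigma_cW_c^*$, and likewise for each $c'$. The identity $P_c=\sum P_{c'}$ becomes
$$
\Sigma_c=G\,\Big(\bigoplus_{c'}\Sigma_{c'}\Big)\,\widetilde G^*.
$$
By \eqref{eq:Pupper}, the middle factor has only $o(n)$ singular values above $KN^\beta/\delta$. Part (i) and \eqref{eq:weyl} then give
$$
\delta^{-1}N^{o(1)}=\sigma_{(1-\beta)n}(\Sigma_c)\le\sigma_{\al n}(G)\cdot\frac{KN^\beta}{\delta}\cdot\sigma_{(1-\al-2\beta)n}(\widetilde G).
$$
Hence $\sigma_{\al n}(G)\ge K^{-\al-2\beta}N^{-\beta-o(1)}$, and $\beta$ is arbitrary.
\end{proof}

\subsection{General entries}

Fix a set of at most $N^C$ points $z_j$ with $|z_j|\le1-\eps$, and a number $\eta\ge N^{-1+\theta}$. Put
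$$
\Lambda(X)=1+\max_{j,a,b}|\mathbf G_{ab}(z_j,\eta)|.
$$
We write $\partial^p$ for any partial derivative of order $p$ in the real coordinates of the entries of $X$.

\begin{lemma}\label{lem:compare}
Let $F=F_N$ be a smooth real function of a matrix, invariant under conjugation by diagonal sign matrices. Suppose that $|\partial^pF|\le\vartheta_N\Lambda^p$ for $1\le p\le6$, where $\vartheta_N\to0$. If $F$ converges in probability to a constant for the Ginibre matrix, then it converges to the same constant for $X$.
\end{lemma}

\begin{proof}
Let $\psi$ be smooth and compactly supported. Then $\Psi=\psi\circ F$ satisfies $|\partial^p\Psi|\le C\vartheta_N\Lambda^6$ for $1\le p\le6$. It suffices to show that $\E\Psi$ changes by $O(\vartheta_N)$ when the entries of $X$ are replaced, one after the other, by Gaussian entries.

Every matrix that occurs below has independent entries with one of the two laws, except that at most two entries are multiplied by factors in $[0,1]$. W.o.p.\ all entries are bounded by $N^{-1/3}$. By (B) and the resolvent identity, w.o.p.\ $\Lambda\le C$ simultaneously for all values of these factors. Also $\Lambda\le1+1/\eta\le 2N$ always. In each expected Taylor remainder we may therefore treat $\Lambda$ as bounded.

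When the entry $(a,b)$ is replaced, expand $\Psi$ in that entry around $0$. The terms of order at most two have the same expectation for both laws, and the fourth-order remainder is $O(\vartheta_NN^{-2})$. There remain finitely many terms $O(N^{-3/2})\E\Phi(X')$, where $\Phi$ is a third derivative of $\Psi$ in the entry $(a,b)$, and $X'$ is the current matrix with that entry set to $0$. The $N$ diagonal entries contribute $O(\vartheta_NN^{-1/2})$ in total.

Let $a\ne b$, and let $J$ be the diagonal sign matrix whose only $-1$ is at position $a$. Conjugation by $J$ changes the sign of the entry $(a,b)$, so $\Phi(JX'J)=-\Phi(X')$. Replace all other off-diagonal entries in row $a$ and column $a$ of $X'$ by Gaussian ones. There are fewer than $2N$ replacements, and by a second-order expansion each changes $\E\Phi$ by $O(\vartheta_NN^{-3/2})$. The law of the resulting matrix is invariant under conjugation by $J$, so $\Phi$ has mean zero for it. Thus $\E\Phi(X')=O(\vartheta_NN^{-1/2})$, and each off-diagonal entry contributes $O(\vartheta_NN^{-2})$.
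\end{proof}

We write $A=A'+\Err(r,t)$ if $A-A'$ is the sum of a matrix of rank at most $r$ and a matrix of trace norm at most $t$. Let $c$ be a cell of side $\delta$ and let $m=N^{\theta+o(1)}$ be an integer, with $0<7\theta<1-2d$. Lemma \ref{lem:rational} provides at most $8m^2$ deterministic points $z_j\in\partial c$ and weights $a_j$, with $\sum|a_j|\le C\delta$, such that the matrix
\begin{equation}\label{eq:Phat}
\widehat P_c=\sum_ja_jY_j^*(Y_jY_j^*+\eta^2)^{-1},\qquad Y_j=z_j-X,\quad\eta=\delta^2m^{-6},
\end{equation}
satisfies, w.o.p.,
\begin{equation}\label{eq:approx}
\delta P_c=\delta\widehat P_c+\Err\big(o(N\delta^2),\,CN\delta^2m^{-6}\big).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:window} in general]
Define
$$
\varphi(A)=AA^*(AA^*+m^{-2})^{-1},\qquad\widehat\Pi_c=\varphi(\delta\widehat P_c).
$$
The matrix $\varphi(A)$ lies between $0$ and $I$, and is the upper-left block of $1+\frac im(\mathbf H(A)-\frac im)^{-1}$. By the resolvent identity, a perturbation of $A$ of rank $r$ changes $\varphi(A)$ by rank at most $2r$, and one of trace norm $t$ changes it by trace norm at most $2mt$. So \eqref{eq:approx} gives
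\begin{equation}\label{eq:Pihat}
\widehat\Pi_c=\varphi(\delta P_c)+\Err\big(o(N\delta^2),\,CN\delta^2m^{-5}\big),
\end{equation}
where both error terms are Hermitian and of norm at most one.

\emph{Derivative bounds.} Call a matrix-valued function $A(X)$ \emph{tame} if $\|A\|\le m^C$ and $\|\partial^pA\|_1\le m^C\Lambda^p$ for $1\le p\le6$, with an absolute constant $C$. The matrix $\partial^p\mathbf G$ is a linear combination, with bounded coefficients, of boundedly many rank-one matrices
$$
\mathbf Ge_{a_1}\,\mathbf G_{b_1a_2}\cdots\mathbf G_{b_{p-1}a_p}\,e_{b_p}^*\mathbf G.
$$
Since $\eta\|\mathbf Ge_a\|^2=\eta\|\mathbf G^*e_a\|^2=\operatorname{Im}\mathbf G_{aa}\le\Lambda$, the function $\eta\mathbf G(z_j,\eta)$ is tame. By the Leibniz rule, tameness is preserved by taking blocks, adjoints and products. It is also preserved by linear combinations of $m^{O(1)}$ terms with coefficients of size at most $m^{O(1)}$, and by $A\mapsto(A+\tau)^{-1}$ when $A\ge0$ and $\tau\ge m^{-2}$. The matrix $Y_j^*(Y_jY_j^*+\eta^2)^{-1}$ is a block of $\mathbf G(z_j,\eta)$, and $\delta|a_j|/\eta\le Cm^6$. Hence $\delta\widehat P_c$ and $\widehat\Pi_c$ are tame.

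\emph{Part (i).} Let $F=(N\delta^2)^{-1}\Tr\widehat\Pi_c$, a unitarily invariant function. It satisfies the hypothesis of Lemma \ref{lem:compare} with $\vartheta_N=m^C/(N\delta^2)$, which tends to zero when $\theta$ is small. By \eqref{eq:Pihat},
$$
F=\frac1{N\delta^2}\sum_{k\le n_c}\frac{\delta^2\sigma_k(P_c)^2}{\delta^2\sigma_k(P_c)^2+m^{-2}}+o(1).
$$
For the Ginibre matrix this tends to $\nu$, hence it does so for $X$. The sum has $(\nu+o(1))N\delta^2$ terms, each at most one. Therefore $\sigma_k(P_c)\ge1/(m\delta)$ for all but $o(n_c)$ indices $k\le n_c$. Since $\theta$ is arbitrarily small, this and \eqref{eq:Pupper} prove (i).

\emph{Part (ii).} Apply the construction to every subcell $c'$, with side $\delta'=\delta/K$ and with $m=K^2$. This is allowed if $C_0\ge16$. By (i), all but $o(n_{c'})$ of the nonzero singular values of $\delta'P_{c'}$ exceed $m^{-1/4}$. The corresponding eigenvalues of $\varphi(\delta'P_{c'})$ are within $m^{-3/2}=K^{-3}$ of $1$, and the range of $\varphi(\delta'P_{c'})$ is $E_{c'}$. Summing \eqref{eq:Pihat} over the subcells gives
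\begin{equation}\label{eq:Mhat}
\widehat{\mathcal M}:=\sum_{c'}\widehat\Pi_{c'}=\mathcal M+\Err\big(o(n_c),\,Cn_cK^{-3}\big),\qquad\mathcal M:=\sum_{c'}\Pi_{c'},
\end{equation}
with Hermitian errors. The nonzero eigenvalues of $\mathcal M$ are the squared singular values of $G_{c,K}$.

Fix $\al\in(0,1)$ and put $g(x)=x_+/(x_++K^{-2\al})$. This function is nondecreasing, takes values in $[0,1]$ and is $K^2$-Lipschitz. By interlacing, a Hermitian perturbation of rank $r$ changes $\Tr g(\cdot)$ by at most $r$. By Lidskii's theorem, one of trace norm $t$ changes it by at most $K^2t$. So \eqref{eq:Mhat} yields
$$
F:=\frac{\Tr g(\widehat{\mathcal M})}{N\delta^2}
=\frac1{N\delta^2}\sum_{k\le n_c}\frac{\sigma_k(G_{c,K})^2}{\sigma_k(G_{c,K})^2+K^{-2\al}}+o(1).
$$
The matrix $G_{c,K}$ has slope $\ell$ if and only if the right-hand side tends to $\nu\al$ for every $\al\in(0,1)$. We have proved this for the Ginibre matrix. As $\widehat{\mathcal M}\ge0$, the function $g(\widehat{\mathcal M})$ is tame. Thus Lemma \ref{lem:compare} applies to $F$ with $\vartheta_N=K^{C}/(N\delta^2)$, which tends to zero if $C_0$ is large enough.
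\end{proof}

\subsection{Distribution of the singular values}

The singular values of a product are not determined by those of its factors, because expansions and contractions may cancel. The next lemma shows that it is enough to exclude cancellation between neighbors.

\begin{lemma}\label{lem:chain}
Fix $L\ge2$ and $\ell>0$. Let $A_1,\dots,A_L$ be random $n\times n$ matrices, with arbitrary dependence. If each $A_j$ has slope $\ell$ and each $A_jA_{j+1}$ has slope $2\ell$, then $A_1\cdots A_L$ has slope $L\ell$.
\end{lemma}

\begin{proof}
Replace by $1$ the singular values of each $A_j$ that lie outside $[N^{-2\ell},N^\ell]$. This changes every product by rank $o(n)$. So we may assume that all logarithms of singular values below are $O(\log N)$.

Equip the positive definite $n\times n$ matrices with the distance
$$
\mathsf d(x,y)=\frac{\|\log(x^{-1/2}yx^{-1/2})\|_2}{2\ell\sqrt n\log N}.
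$$
It satisfies the semiparallelogram law \cite[Chapter 6]{Bh}: any $y_0,y_1$ have a midpoint $y$ such that, for all $x$,
\begin{equation}\label{eq:cat}
\mathsf d(x,y)^2\le\tfrac12\mathsf d(x,y_0)^2+\tfrac12\mathsf d(x,y_1)^2-\tfrac14\mathsf d(y_0,y_1)^2.
\end{equation}
Put $x_0=I$ and $x_j=(A_1\cdots A_j)(A_1\cdots A_j)^*$. For $i<j$, the eigenvalues of $x_i^{-1}x_j$ are the squared singular values of $A_{i+1}\cdots A_j$. The hypotheses give
$$
\mathsf d(x_{j-1},x_j)^2\to\tfrac13,\qquad\mathsf d(x_{j-1},x_{j+1})^2\to\tfrac43.
$$
Let $y$ be the midpoint of $x_{j-1}$ and $x_{j+1}$. Taking $x=x_j$ in \eqref{eq:cat} shows that $\mathsf d(x_j,y)\to0$. Taking $x=x_0$ then shows that $D_j=\mathsf d(x_0,x_j)^2$ satisfies $D_{j+1}-2D_j+D_{j-1}\ge\frac23-o(1)$. As $D_0=0$ and $D_1\to\frac13$, we obtain $D_L\ge L^2/3-o(1)$. In terms of the bounded nondecreasing function
$$
u(\al)=-\frac{\log\sigma_{\al n}(A_1\cdots A_L)}{\ell\log N},
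$$
this reads $\int_0^1u^2\ge L^2/3-o(1)$.

By Horn's inequalities, the product of the $k$ largest singular values is submultiplicative, with equality for $k=n$. Hence $v(t)=\int_0^t(u(\al)-L\al)\,\dd\al$ satisfies $v\ge-o(1)$ uniformly, and $v(1)=o(1)$. Integration by parts gives
$$
\int_0^1u\,(u-L\al)\,\dd\al=u(1)v(1)-\int_0^1v\,\dd u\le o(1).
$$
Consequently
$$
\int_0^1(u-L\al)^2\dd\al=2\int_0^1u\,(u-L\al)\,\dd\al+\frac{L^2}3-\int_0^1u^2\,\dd\al\le o(1).
$$
Since $u$ is monotone, $u(\al)\to L\al$ for every $\al\in(0,1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for i.i.d.\ matrices]
Fix a small $\eps>0$. Choose $L$ so large that $\ell=(1/2-2\eps)/L$ is smaller than $\eps/C_0$, and put
$$
K=\lceil N^\ell\rceil,\qquad\delta_j=N^{-\eps}K^{-j}\quad(0\le j\le L).
$$
Then $\delta_L=N^{-1/2+\eps+o(1)}$. Let $\mathcal Q_0$ be the family of cells in $\mathcal B$ given by the square grid of mesh $\delta_0$, and let $\mathcal Q_j$ be the family of their subcells of side $\delta_j$. By (A), the number $n$ of eigenvalues in these cells is at least $(1-C\eps)N$. Let $R'$ be the $N\times n$ matrix of the corresponding eigenvectors, and let $R_c$ consist of those belonging to a cell $c$.

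Order the cells compatibly with the subdivisions and put $\mathbf U_j=(U_c)_{c\in\mathcal Q_j}$. Then $\mathbf U_j=\mathbf U_{j-1}A_j$ and $R'=\mathbf U_LB$, where
$$
A_j=\bigoplus_{c\in\mathcal Q_{j-1}}G_{c,K},\qquad B=\bigoplus_{c\in\mathcal Q_L}U_c^*R_c.
$$
This gives the exact factorization
\begin{equation}\label{eq:factor}
R'=\mathbf U_0\,A_1\cdots A_L\,B.
\end{equation}
Moreover $A_jA_{j+1}=\bigoplus_{c\in\mathcal Q_{j-1}}G_{c,K^2}$. Cells of equal side have asymptotically equal dimensions, and Proposition \ref{prop:window} is uniform in the cell. Hence $A_j$ has slope $\ell$ and $A_jA_{j+1}$ has slope $2\ell$. By Lemma \ref{lem:chain}, $A_1\cdots A_L$ has slope $1/2-2\eps$. It remains to control the two outer factors.

\emph{The largest scale.} We have $\|\mathbf U_0\|\le|\mathcal Q_0|^{1/2}\le CN^\eps$. Stacking the matrices $U_c^*P_c$, $c\in\mathcal Q_0$, gives a left inverse of $\mathbf U_0$. By \eqref{eq:Pupper}, this left inverse is the sum of a matrix of rank $o(N)$ and a matrix of norm at most $|\mathcal Q_0|^{1/2}N^{2\eps}\le N^{4\eps}$. So all but $o(N)$ of the $n$ singular values of $\mathbf U_0$ are at least $N^{-4\eps}$.

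\emph{The smallest scale.} We have $\|B\|\le\max_{c\in\mathcal Q_L}\sqrt{n_c}\le N^{2\eps}$. Call $i$ good if $\la_i$ is simple and its projector $r_iL_i$ has norm at most $N^{1/2+\eps}$. By Lemma \ref{lem:overlap}, only $o(N)$ indices with $\la_i\in\mathcal B$ are not good. For $c\in\mathcal Q_L$, let $\mathbf L_c$ be the $n_c\times N$ matrix with row $L_i$ for good $i$ and a zero row otherwise. Then $\|\mathbf L_c\|\le N^{1/2+3\eps}$ and
$$
\bigoplus_{c\in\mathcal Q_L}U_c^*P_c=B\bigoplus_{c\in\mathcal Q_L}\mathbf L_c+\big(\text{a matrix of rank }o(N)\big).
$$
By Proposition \ref{prop:window}(i), the left-hand side has $n-o(N)$ singular values above $N^{1/2-2\eps}$. So all but $o(N)$ singular values of $B$ are at least $N^{-5\eps}$.

Up to perturbations of rank $o(N)$, both $\mathbf U_0$ and $B$ therefore have all $n$ singular values in $[N^{-5\eps},N^{5\eps}]$. By \eqref{eq:factor}, for every $\al\in(0,1)$, with probability tending to one,
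$$
\Big|\frac{\log\sigma_{\al n}(R')}{\log N}+\frac\al2\Big|\le13\eps.
$$
Finally, $R'$ is obtained from $R$ by deleting $N-n\le C\eps N$ columns, so $\sigma_{k+N-n}(R)\le\sigma_k(R')\le\sigma_k(R)$. Letting $\eps\to0$ completes the proof.
\end{proof}

\subsection{Resolvent estimates}\label{sec:estimates}

Put $\phi(z)=\log\|(z-X)^{-1}\|$. We have $\|(z-X)^{-1}\|\le\|z-X\|^{N-1}/|\det(z-X)|$. On the event $\|X\|\le C$ this gives $\phi_+(z)\le CN+\sum_i|\log|z-\la_i||$ on $\D$, so $\|\phi_+\|_{L^2(\D)}\le CN$. By (C) and Markov's inequality, for each $D$ there is $B$ such that $\{\phi>B\log N\}\cap\D$ has area at most $N^{-4}$ with probability $1-O(N^{-D})$. By the Cauchy--Schwarz inequality, with such probability,
\begin{equation}\label{eq:logint}
\int_\D(\phi-B\log N)_+\le C/N.
\end{equation}
We also recall that the logarithm of the norm of a holomorphic matrix function is subharmonic.

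\begin{lemma}\label{lem:crude}
Fix $\theta>0$. W.o.p., $\phi(z)\le N^\theta$ for all $z$ with $|z|\le1-\eps/2$ at distance at least $N^{-3}$ from the spectrum.
\end{lemma}

\begin{proof}
Let $I=\{i:|\la_i-z|\le2N^{-1/2}\}$. By (A), w.o.p.\ $|I|\le N^{\theta/2}$ for all such $z$. The function $w\mapsto\prod_{i\in I}(w-\la_i)\,(w-X)^{-1}$ is holomorphic near the closed disk of radius $N^{-1/2}$ about $z$, and its norm there is at most $e^{\phi(w)}$. The mean value inequality and \eqref{eq:logint} give
$$
\phi(z)+\sum_{i\in I}\log|z-\la_i|\le B\log N+C.
$$
Thus $\phi(z)\le(B+3N^{\theta/2})\log N+C$, which is at most $N^\theta$ for large $N$.
\end{proof}

\begin{lemma}\label{lem:rational}
Let $c$ be a cell of side $\delta=N^{-d+o(1)}$, and let $m=N^{\theta+o(1)}$ be an integer with $0<7\theta<1-2d$. There are at most $8m^2$ deterministic points $z_j\in\partial c$ and weights $a_j$, with $\sum|a_j|\le C\delta$, such that the matrix \eqref{eq:Phat} satisfies \eqref{eq:approx} w.o.p. Consequently \eqref{eq:Pupper} holds.
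\end{lemma}

\begin{proof}
Cut each side of $c$ into $m$ segments of length $\delta/m$. On each segment, discretize the Cauchy integral $\mathbf 1_c(w)=\frac1{2\pi i}\oint_{\partial c}\frac{\dd z}{z-w}$ by the $m$-point Gauss--Legendre rule. This rule has positive weights and is exact for polynomials of degree less than $2m$. We obtain
$$
f(w)=\sum_j\frac{a_j}{z_j-w},\qquad\sum_j|a_j|\le C\delta.
$$
If $\dist(w,\partial c)\ge\delta/m$, the Taylor series of $z\mapsto(z-w)^{-1}$ at the midpoint of a segment converges on that segment with ratio at most $1/2$. Hence
\begin{equation}\label{eq:quad}
|f(w)-\mathbf 1_c(w)|\le Cm4^{-m}.
\end{equation}

For $t\in[\delta/m,2\delta/m]$, let $\mathcal C$ be the collar between the squares of sides $\delta-2t$ and $\delta+2t$ concentric with $Q$, together with its conjugate in the real case. We choose $t$ so that $\partial\mathcal C$ is at distance at least $N^{-3}$ from the spectrum. This is possible because $\delta/m\ge N^{-1/2}$, while each eigenvalue excludes a set of values of measure $O(N^{-3})$. By (A), $n_{\mathcal C}=o(N\delta^2)$. By (C), w.o.p.\ no $z_j$ is an eigenvalue.

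The function $f-\mathbf 1_c$ is holomorphic outside $\mathcal C$ and vanishes at infinity. Therefore
$$
(f(X)-P_c)(1-P_{\mathcal C})=-\frac1{2\pi i}\oint_{\partial\mathcal C}\big(f(w)-\mathbf 1_c(w)\big)(w-X)^{-1}\dd w.
$$
By \eqref{eq:quad} and Lemma \ref{lem:crude} with exponent $\theta/2$, the right-hand side has norm at most $e^{-m}$. Thus
$$
P_c=\sum_ja_jY_j^{-1}+\Err\big(o(N\delta^2),\,Ne^{-m}\big).
$$

The matrix $Y_j^{-1}-Y_j^*(Y_jY_j^*+\eta^2)^{-1}$ has singular values $\eta^2/(s(s^2+\eta^2))$, where $s$ runs over the singular values of $Y_j$. Put $\eta_1=\delta^2m^{-3}$. By (B), at most $CN\eta_1$ values of $s$ lie below $\eta_1$, and a dyadic summation gives
$$
\sum_{s>\eta_1}\frac{\eta^2}{s^3}\le\frac{CN\eta^2}{\eta_1^2}=CNm^{-6}.
$$
Multiply by $\delta a_j$ and sum over $j$. The ranks add up to $O(m^2N\eta_1)=O(N\delta^2/m)$, and the trace norms to $O(N\delta^2m^{-6})$. This proves \eqref{eq:approx}.

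Finally, $\|\delta\widehat P_c\|\le C\delta^2/\eta=Cm^6$, and the trace norm error in \eqref{eq:approx} has only $o(N\delta^2)$ singular values above $1$. Taking $\theta<\beta/7$ gives \eqref{eq:Pupper}.
\end{proof}

The last lemma is a weak form of the known results on diagonal overlaps \cite{Os,RealOv}. We include a short proof that covers both symmetry classes and allows multiple eigenvalues.

\begin{lemma}\label{lem:overlap}
Fix $\theta>0$. All but $o(N)$ of the eigenvalues in $\mathcal B$, counted with multiplicity, are simple and have a spectral projector of norm at most $N^{1/2+\theta}$.
\end{lemma}

\begin{proof}
Fix $\kappa\in(0,1)$. Call $i$ isolated if $|\la_i-\la_j|>2\kappa N^{-1/2}$ for all $j\ne i$. Let $f\ge0$ be smooth and compactly supported, with integral one. Subtracting the contribution of close pairs and using (D), we find for each non-real $z\in\D$
$$
\liminf_{N\to\infty}\E\sum_{i\text{ isolated}}f\big(\sqrt N(\la_i-z)\big)\ge\frac{1-C\kappa^2}\pi.
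$$
Integrating over $z$ and applying Fatou's lemma, the expected number of non-isolated indices is at most $(C\kappa^2+o(1))N$.

If $i$ is isolated, $(w-\la_i)(w-X)^{-1}$ is holomorphic on the disk of radius $\kappa N^{-1/2}$ about $\la_i$, and equals $P_{\{\la_i\}}$ at the center. So $\log\|P_{\{\la_i\}}\|$ is at most $-\frac12\log N$ plus the average of $\phi$ on this disk. These disks are disjoint, hence
$$
\sum_{i\text{ isolated},\ \la_i\in\mathcal B}\Big(\log\|P_{\{\la_i\}}\|-\frac{1+\theta}2\log N\Big)_+
\le\frac N{\pi\kappa^2}\int_\D\Big(\phi-\Big(1+\frac\theta2\Big)\log N\Big)_+.
$$
By (C), the integrand is nonzero on a set of area $o(1)$. By \eqref{eq:logint}, the integral is then $o(\log N)$. So only $o(N)$ isolated eigenvalues in $\mathcal B$ have a projector of norm larger than $N^{1/2+\theta}$. Since $\kappa$ is arbitrary, the lemma follows.
\end{proof}

\end{document}
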